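\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Af}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\rb}{{\bar\rho}}
\newcommand{\qq}{\mathfrak q}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\red}{{\rm red}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Frob}{{\rm Frob}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
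\title{Big Hecke algebras of totally real fields at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of degree $d$ and let $p$ be any prime. For $d\ge2$ we prove that, in minimal level, the big $p$-adic Hecke algebra of $F$ is the reduced quotient of a universal pseudodeformation ring and has pure dimension $1+2d$. Nothing is assumed about the image of the residual representation, its genericity at $p$, or the ramification of $p$ in $F$. We then descend modulo $p$ to nonminimal level. For $p=2$ this shows, over every totally real field, that every constant-determinant characteristic-$2$ point of the deformation space of an eigenform of odd level is pro-modular.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hecke operators acting on modular forms of all weights generate a big Hecke algebra. Its local components are indexed by semisimple mod-$p$ Galois representations $\rb$, and each component is a quotient of a pseudodeformation ring of $\rb$. One wants to know the dimension of this quotient, and whether it accounts for the whole deformation space. We study both questions over a totally real field $F$ of degree $d$. The representation $\rb$ may be reducible or even trivial, and $p$ may be $2$.

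\subsection{Historical context}
\begin{itemize}
\item[1998--2001] For $F=\QQ$, Gouv\^ea and Mazur \cite{GM} show that modular points are dense in unobstructed deformation spaces. B\"ockle \cite{Bo} treats many obstructed irreducible $\rb$.
\item[2011--23] Chenevier \cite{C11} and Allen \cite{A19} extend this to Hilbert modular forms with $p$ totally split. For $p$ unramified there is the work of Gee--Newton \cite{GN} combined with \cite{BHHMS}. Outside the unobstructed case these results need a Taylor--Wiles hypothesis and conditions on $\rb$ at $p$.
\item[2012--18] Nicolas, Serre and Bella\"iche \cite{NS,Be} identify the mod-$2$ Hecke algebra of level one with $\FF_2[[x,y]]$ and with a pseudodeformation ring. Bella\"iche--Khare, Deo and Medvedovsky \cite{BK,D17,M} bound the dimension from below in other characteristics.
\item[2022] Deo and Medvedovsky \cite{DM} prove that in levels $3$ and $5$ the mod-$2$ Hecke algebra and the pseudodeformation ring of $1\oplus1$ have the same reduced quotient. Their paper is the starting point of this one.
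\item[2025--26] Following Pan \cite{Pan} and Deo \cite{D23}, Zhang \cite{Z} determines the dimension for $F=\QQ$ and $p$ odd. Under a condition at $p$ he also proves density for reducible $\rb$, with a partial extension to abelian $F$ in which $p$ splits completely. The preprints \cite{O1,O2} prove the dimension formula for $F=\QQ$ and $p=2$, and the pro-modularity of odd irreducible $2$-adic representations. Dotto and Thorne \cite{DT} prove modularity of ordinary residually reducible representations over any $F$, when $p$ is odd and $\rb$ is not scalar on $G_{F(\zeta_p)}$.
\end{itemize}

\subsection{Main results}
Precise definitions are in Section~\ref{defs}. An \emph{eigenform} is a cuspidal Hilbert eigenform with all weights at least $2$ and of the same parity. It is \emph{minimal} if it is unramified above $p$ and, at every other finite place, is a principal series whose two characters have order prime to $p$ on units. For example, eigenforms of level one are minimal.

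Let $\rb$ be the semisimplified reduction of a minimal eigenform $\pi_0$. Let $R$ be the universal ring of totally odd pseudodeformations of $\rb$ that have the determinant of $\pi_0$ and, away from $p$, are no more ramified than $\rb$. No condition is imposed at $p$. Let $\TT$ be the corresponding big Hecke algebra.

\begin{thma}[see Section \ref{proofA}]\label{A}
Let $F\ne\QQ$ be totally real and let $p$ be any prime. Then $R^\red\cong\TT$, and this ring has pure Krull dimension $1+2d$. In particular, eigenforms are Zariski dense in $\Spec R$. If $\rb$ is absolutely irreducible, then $R$ is a reduced complete intersection and $R\cong\TT$.
\end{thma}

Modulo $p$ we can allow more ramification, and $F=\QQ$. Let $\rb$ be semisimple and totally odd. Let $S$ be a finite set of finite places containing those above $p$ and those where $\rb$ ramifies. Write $\bar R_S$ for the universal characteristic-$p$ ring of totally odd pseudodeformations with constant determinant that are unramified outside $S$. It surjects onto the $\rb$-component $A_S$ of the mod-$p$ Hecke algebra of levels supported in $S$.

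\begin{thma}[see Section \ref{modp}]\label{B}
Let $F$ be totally real and let $p$ be any prime. Suppose that there is a finite totally real Galois $p$-extension $F'/F$, unramified outside $S$ and ramified at every place of $S$ not above $p$, such that $\rb|_{G_{F'}}$ is the reduction of a minimal eigenform. Then $\bar R_S^\red\cong A_S^\red$, and this ring has pure dimension $2d$.
\end{thma}

The hypothesis holds if $\rb$ comes from level one and $S$ consists of the places above $p$. For $F=\QQ$ one may add to $S$ any primes $\ell\equiv1\bmod p$. For $p=2$ the hypothesis can always be met by enlarging $S$, provided that $\rb$ comes from odd level.

\begin{thma}[see Section \ref{modp}]\label{C}
Let $F$ be totally real and $p=2$. Let $\rb$ be $1\oplus1$, or the reduction of any eigenform of odd level. Then $\bar R_S$ has pure dimension $2d$ for every $S$, and every $S$ is contained in a finite set $S'$ with $\bar R_{S'}^\red\cong A_{S'}^\red$.
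\end{thma}

Thus every continuous, finitely ramified representation $G_F\to{\rm SL}_2(\FF_{2^f}[[z]])$ with pro-$2$ image is a point of a mod-$2$ Hecke algebra of Hilbert modular forms.

\subsection{Overview of proofs}
Theorem~\ref{A} rests on three statements.
\begin{enumerate}
\item The special fiber of $\Spec R$ is connected in dimension $2d-1$ (Proposition~\ref{conn}). We replace the coefficients of the relations of the Galois group by indeterminates. This gives a normal variety in which the pseudodeformation space is cut out by the expected number of equations. No bound on any Selmer group is needed.
\item Some component of $\Spec\TT$ has dimension $1+2d$ (Proposition~\ref{fern}).
\item If such a component contains a characteristic-$p$ point with large image, then all components of $\Spec R$ through that point lie in $\Spec\TT$ (Proposition~\ref{patch}). Here we patch the big Hecke algebra itself, in place of a cohomology group. Its flatness over the diamond operators comes from multiplication by one modular form. The $p$-adic Langlands correspondence is not used, which is why $p$ may behave arbitrarily in $F$.
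\end{enumerate}
Theorem~\ref{B} follows by applying Theorem~\ref{A} over $F'$ and restricting $q$-expansions to the diagonal.

\subsection{Comparison with earlier methods}
Propagating modularity through one-dimensional primes is the strategy of Skinner and Wiles \cite{SW99}; see also \cite{A14,Pan}. The twisting in Section~\ref{patchsec} adapts a device of Kisin \cite{Ki} and Khare--Wintenberger \cite{KW}, and Galois groups are also patched in \cite{DT}. The duality between forms and Hecke operators is that of Hida \cite{Hi}, and Calegari \cite{Cal} uses $q$-expansions to make patched modules cyclic. Statement (2) is an infinite fern argument \cite{GM,C11}; critical refinements are handled for unitary groups in \cite{HS}. The congruence for diagonal restrictions goes back to Ritter and Weiss \cite{RW}, and its use for base change is in the spirit of \cite{TV}.

\section{Definitions and notation}\label{defs}

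Fix an isomorphism $\bar\QQ_p\cong\mathbb C$. Let $E/\QQ_p$ be a finite extension containing the Galois closure of $F$, with integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. Our statements are insensitive to enlarging $E$, and we do so freely. Write $S_p$ for the set of places above $p$, $\Af$ for the finite adeles, and $\mathfrak d$ for the different of $F$. At a place $v$ we write $G_v$, $I_v$, $k_v$ and $Nv=|k_v|$ as usual, and $h^i=\dim H^i$.

\subsection{Pseudodeformation rings}\label{rings}
Pseudorepresentations are pairs (trace, determinant) in the sense of \cite{C14}. Let $\rb:G_F\to\GL_2(\FF)$ be semisimple and totally odd. Let $S\supseteq S_p$ be a finite set of finite places outside which $\rb(I_v)$ has order prime to $p$. Let $\Gamma_S$ be the Galois group over $F$ of the maximal pro-$p$ extension of $\bar F^{\ker\rb}$ unramified outside $S$ and $\infty$. It is topologically finitely generated.

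Fix a totally odd lift $\psi:\Gamma_S\to\OO^\times$ of $\det\rb$. Let $R_S$ be the universal ring of pseudodeformations $(t,\psi)$ of $\rb$ on $\Gamma_S$ such that $t$ vanishes on complex conjugations. It is complete local noetherian, and it is topologically generated by traces of Frobenius elements. Put $\bar R_S=R_S/\varpi$. If $\rb$ is unramified outside $S$, then all pseudodeformations on $G_{F,S}$ factor through $\Gamma_S$ \cite[Lemma 3.8]{C14}, so this is the ring of the introduction.

We use the following facts from \cite{C14} and \cite[Theorems 2.20 and 3.8]{WE}, for finitely generated groups, discrete or profinite. The universal Cayley--Hamilton algebra is a finite module over the ring of pseudorepresentations. The scheme of representations is affine and of finite type over that ring, and is a $\PGL_2$-torsor over the irreducible locus. Its GIT quotient maps to the spectrum of that ring by a finite universal homeomorphism. Its completed local rings at $\FF$-points are lifting rings.

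\subsection{Eigenforms and $q$-expansions}\label{forms}
Let $k,n\in\ZZ^d$ with $2n-k$ parallel. A form of weight $(k,n)$ is a function $f(g,\mathbf z)$ on $\GL_2(\Af)\times\mathfrak H^d$, smooth in $g$, holomorphic in $\mathbf z$ and at the cusps, such that
\[f(\gamma g,\gamma\mathbf z)=\det(\gamma)^{-n}j(\gamma,\mathbf z)^kf(g,\mathbf z)\qquad(\gamma\in\GL_2^+(F)).\]
There are functions $c_f^0,c_f:\Af^\times\to\bar\QQ_p$ with
\begin{equation}\label{qexp}
y_p^n\,f\big({\rm diag}(y,1),\mathbf z\big)=c_f^0(y)+\sum_{\xi\gg0}c_f(\xi y)\,q^\xi,\qquad q^\xi=e^{2\pi i\,{\rm Tr}(\xi\mathbf z)}.
\end{equation}
These expansions multiply when forms are multiplied. We call a function \emph{integral} if it takes values in $\bar\ZZ_p$. Congruences are modulo the maximal ideal of $\bar\ZZ_p$.

We regard an eigenform $\pi$ as an irreducible $\GL_2(\Af)$-module of cusp forms. The functions $y_p^{-n}c_f(y)$, for $f\in\pi$, form its Kirillov model. We normalize its Galois representation $\rho_\pi$ so that the spherical Kirillov function is $y\mapsto\lambda_\pi(y\mathfrak d)$, where $\lambda_\pi$ is the multiplicative function on integral ideals with
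\[\lambda_\pi(v^j)=\tr{\rm Sym}^j\rho_\pi(\Frob_v).\]
The same formula defines $t(\fa)$ for any pseudorepresentation. The central character takes the value $Nv\cdot\det\rho_\pi(\Frob_v)$ at a uniformizer. We use freely that $\rho_\pi$ is irreducible and satisfies local-global compatibility at all finite places, and that Galois conjugates and solvable totally real base changes of eigenforms are eigenforms.

\begin{lemma}\label{lift}
Let $S\supseteq S_p$. For finitely many $\pi$, let $c_\pi$ be a bounded Kirillov function of the prime-to-$S$ part of $\pi$, and suppose that $c=\sum c_\pi$ is integral. Then there are $f_\pi\in\pi$, with prime-to-$S$ part $c_\pi$, such that $\sum c_{f_\pi}(y)$ is congruent to $c(y^S)$ if $y_S$ is a unit and is zero otherwise.
\end{lemma}
\begin{proof}
A local Kirillov model contains all locally constant functions of compact support. At $S$, take such a function supported on the units and close enough there to $y_p^{-n}$.
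\end{proof}

\subsection{Hecke algebras and duality}\label{duality}
A point $R_S\to\bar\ZZ_p$ is \emph{modular} if it comes from some $\rho_\pi$. The big Hecke algebra $\TT_S$ is the quotient of $R_S$ by the intersection of the kernels of the modular points. It is reduced and $\OO$-flat. In the setting of Theorem~\ref{A} we take $S=S_p$ and $\psi=\det\rho_{\pi_0}$, and write $\Gamma,R,\TT$.

For a finite set of eigenforms unramified outside $S$, consider the $\ZZ_p$-algebra generated by the tuples $T_v=(\tr\rho_\pi(\Frob_v))_\pi$ and $S_v=(\det\rho_\pi(\Frob_v))_\pi$ for $v\notin S$. Let $\mathbb H_S$ be the inverse limit of these algebras. Then $A_S$ is the $\rb$-component of $\mathbb H_S\otimes\FF$ modulo the relations $S_v=\det\rb(\Frob_v)$.

Suppose that each $\pi$ in a $\Gal(\bar\QQ_p/E)$-stable set comes with a finite-dimensional space $V_\pi$ of bounded functions on a fixed set, compatibly with Galois conjugation. Suppose that $V=\bigoplus V_\pi$ embeds in the space of all functions, and carries commuting $E$-rational operators $T(y)$ which preserve each $V_\pi$, span an $\OO$-algebra, and satisfy $c(y)=(T(y)c)(y_0)$ for a fixed $y_0$. For a finite Galois-stable set $\Pi$, let $H_\Pi$ be the image of this algebra on $V_\Pi=\bigoplus_{\pi\in\Pi}V_\pi$. Put $H=\varprojlim H_\Pi$. The pairing $(Tc)(y_0)$ between $H_\Pi\otimes\bar\QQ_p$ and $V_\Pi$ is perfect, and it identifies $\Hom_\OO(H_\Pi,\bar\ZZ_p)$ with the integral functions in $V_\Pi$. Hence
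\begin{equation}\label{dual}
\Hom_{\OO,\rm cont}(H,\bar\FF_p)=\bar V:=\{\text{reductions of integral functions in }V\}.
\end{equation}
The basic example is $V_\pi=\bar\QQ_p\lambda_\pi$, for eigenforms of a fixed determinant.

\subsection{Small and large points}
A point of $\Spec R_S$ is \emph{small} if its semisimple representation is reducible or induced from a character. A \emph{large point} is a prime $\qq\ni\varpi$ with $\dim R_S/\qq=1$ that is not small.

\begin{lemma}\label{small}
The small points lie in a closed set whose special fiber has dimension at most $d$. So every closed subset of $\Spec\bar R_S$ of dimension greater than $d$ contains a large point. At a large point the projective image is Zariski dense in $\PGL_2$.
\end{lemma}
\begin{proof}
A small point is determined by a character of $\Gamma_S$, or by a character $\chi$ of one of its finitely many subgroups of index two such that $\chi\chi^\sigma=\psi$. By class field theory, each such family is a translate of the character space of a profinite abelian group of $\ZZ_p$-rank at most $d$. Each family is finite over $\Spec R_S$, because eigenvalues are integral over $R_S$. This proves the first claim. The second follows because one-dimensional primes are dense in any irreducible closed set of positive dimension.

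If the projective image at a large point were not dense, it would be finite. All traces would then be algebraic over $\FF$, and $R_S/\qq$ would be finite.
\end{proof}

\section{Connectedness of the pseudodeformation space}

\begin{prop}\label{conn}
Every irreducible component of $\Spec\bar R_S$ has dimension at least $2d$. Every irreducible component of $\Spec R_S$ of characteristic zero has dimension at least $1+2d$. If $d\ge2$, any two components of $\Spec\bar R_S$ are joined by a chain of components in which consecutive members meet in dimension at least $2d-1$.
\end{prop}

\subsection{A presentation of the Galois group}
Let $\Phi$ be the free product of $d$ groups of order two and $g\ge2$ infinite cyclic groups. Map it to $\Gamma_S$ with dense image, sending the involutions to the complex conjugations. Let $\Phi'$ be the completion of $\Phi$ in which $\ker\rb$ receives its pro-$p$ topology.

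\begin{lemma}\label{pres}
The kernel $\mathcal N$ of $\Phi'\to\Gamma_S$ is generated, as a closed normal subgroup, by $g-1$ elements $w_1,\dots,w_{g-1}$.
\end{lemma}
\begin{proof}
The group $\mathcal N$ is pro-$p$. By the Frattini argument it suffices to show that $\dim\Hom_{\Phi'}(\mathcal N,M)\le(g-1)\dim M$ for each simple $\FF_p[{\rm im}\,\rb]$-module $M$. All cohomology below has coefficients in $M$. Let $h_0^2$ be the dimension of the space of classes in $H^2(\Gamma_S)$ that vanish at the real places. The complex conjugations lift to involutions of $\Phi'$, so inflation-restriction gives
\[\dim\Hom_{\Phi'}(\mathcal N,M)\le h^1(\Phi)-h^1(\Gamma_S)+h^2_0.\]

Let $S_0$ be the set of finite places outside $S$ where $\rb$ ramifies. Put $G=G_{F,S\cup S_0}$ and $K=\ker(G\to\Gamma_S)$. Restriction to inertia embeds $\Hom_G(K,M)$ in $\bigoplus_{v\in S_0}M(-1)^{G_v}$. This space has dimension $\sum_{S_0}h^2(G_v)$, because $\rb(I_v)$ has order prime to $p$. For the same reason, classes inflated from $H^2(\Gamma_S)$ vanish at $S_0$. By Poitou--Tate, $H^2(G)$ surjects onto the sum of the $H^2(G_v)$ over $S_0$ and the real places, since the $p$-adic places are omitted. Inflation-restriction for $K$ therefore gives
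\[h^2_0-h^1(\Gamma_S)\le h^2(G)-h^1(G)-\sum_{v\mid\infty}h^2(G_v).\]
Tate's Euler characteristic formula and a count of cocycles on $\Phi$ give
\begin{align*}
h^2(G)-h^1(G)&=-h^0(G)+\sum_{v\mid\infty}\big(h^0(G_v)-\dim M\big),\\
h^1(\Phi)&=h^0(G)+(g-1)\dim M+\sum_{v\mid\infty}\big(h^1(G_v)+\dim M-h^0(G_v)\big).
\end{align*}
Add these, and use $h^1(G_v)=h^2(G_v)$ for $v$ real.
\end{proof}

\subsection{Generic relations}
Let $X$ be the $\OO$-scheme of representations of $\Phi$ with determinant $\psi$ and with trace zero on the $d$ involutions. It is a product of $d$ quadrics $a^2+bc=1$ and $g$ translates of ${\rm SL}_2$. So it is a flat complete intersection of relative dimension $2d+3g$ with geometrically integral normal fibers, also for $p=2$.

Let $Y$ be the corresponding scheme of pseudorepresentations and $\mathcal E$ its Cayley--Hamilton algebra. Choose $u_1,\dots,u_m\in\Phi$ that span $\mathcal E$ over $\OO(Y)$. Put $L=(g-1)m$, and define
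\[W=\Big\{(x,\alpha)\in X\times\mathbb A^L:\ \sum_j\alpha_{aj}\,x(u_j)\text{ is scalar for }1\le a\le g-1\Big\}.\]
It is cut out by $3(g-1)$ equations.

\begin{lemma}
The scheme $W$ is integral and $\OO$-flat, of relative dimension $2d+L+3$. It is normal if $d\ge2$.
\end{lemma}
\begin{proof}
Work in a geometric fiber. Let $X_e$ be the locus where the $x(u_j)$ span an algebra of dimension $e$. The three-dimensional subalgebras of $M_2$ are the Borel subalgebras, which form a curve. The two-dimensional ones are \'etale, forming a surface, or nonreduced, forming a curve. An \'etale subalgebra contains only finitely many elements of trace $0$ and determinant $-1$, and the other two kinds contain at most a curve of them. Hence
\[\dim X_3\le1+d+2g,\qquad\dim X_2\le1+d+g,\qquad\dim X_1\le0.\]
So for $e<4$ the codimension of $X_e$ is at least $(4-e)(g-1)+d$.

The fiber of $W$ over a point of $X_e$ is a linear space of dimension $L-(e-1)(g-1)$. Over $X_4$ we get a vector bundle of total dimension $2d+L+3$. The rest of $W$ has dimension at most $d+L+3$. By the number of equations, every component of $W$ has dimension at least $2d+L+3$. Thus each geometric fiber of $W$ is an integral local complete intersection of the expected dimension. If $d\ge2$ it is regular in codimension one, hence normal. The statements over $\OO$ follow.
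\end{proof}

\begin{proof}[Proof of Proposition \ref{conn}]
The quotient $W_0=W/\!/\PGL_2$ is integral, flat and of finite type over $\OO$, of relative dimension $2d+L$, and normal if $d\ge2$. The map $W_0\to Y\times\mathbb A^L$ is finite and universally injective, with the same image as $W$; see \cite{Se} and \S\ref{rings}.

Let $B$ be the completed local ring of $Y$ at $\rb$. It is the pseudodeformation ring of $\Phi'$, and $R_S$ is a quotient of it. The group $\Phi'$ maps continuously to $(\mathcal E\otimes B)^\times$. Write $w_a=\sum_jb_{aj}u_j$ there, with $b_{aj}\in B$. The $b_{aj}$ define a map $\Spec B\to Y\times\mathbb A^L$. Let $Z\subseteq\Spec B$ be the preimage of the image of $W_0$.

A point lies in $Z$ if and only if it underlies a representation in which every $w_a$ is scalar. These scalars are $\pm1$, since $\psi(w_a)=1$. The point lies in $\Spec R_S$ if and only if they all equal $1$. Now $t(w_a)\equiv2$ modulo the maximal ideal. So $Z=\Spec R_S$ as sets if $p$ is odd. If $p=2$, the two sets have the same special fiber, and $\Spec R_S[1/2]$ is open and closed in $Z[1/2]$.

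Let $\hat W_0$ be the spectrum of the completed local ring of $W_0$ at its unique point above the closed point of $Z$. By excellence it has pure dimension $1+2d+L$, and it is irreducible if $d\ge2$. The set $Z$ is homeomorphic to the zero set in $\hat W_0$ of the $L$ functions $\alpha_{aj}-b_{aj}$. Krull's theorem gives the two dimension bounds. By Grothendieck's connectedness theorem \cite[\S19.2]{BS}, the zero set of $j$ elements in a complete local domain of dimension $e$ is connected in dimension $e-j-1$. Applying this to the $\alpha_{aj}-b_{aj}$ together with $\varpi$ gives the last claim.
\end{proof}

\section{The Krull dimension of the Hecke algebra}

Newton and Thorne \cite{NT} prove that
\begin{equation}\label{NT}
H^1_f(F,\ad^0\rho_\pi)=0\quad\text{for every eigenform $\pi$ without CM.}
\end{equation}
There is no condition on $p$ or on $\rb$.

\begin{lemma}\label{upper}
At a modular point without CM, the tangent space of $\Spec R_S[1/p]$ has dimension at most $2d$. Moreover, $\dim\TT_S\le1+2d$.
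\end{lemma}
\begin{proof}
The local components of $\pi$ are generic, so $H^2(G_v,\ad^0\rho_\pi)=0$ for all $v$. Hence the local quotient $H^1/H^1_f$ vanishes for $v\nmid p$ and has dimension $2[F_v:\QQ_p]$ for $v\mid p$. The first claim now follows from \eqref{NT}. A component of $\Spec\TT_S$ either contains such a point, or has dimension at most $1+d$ by Lemma~\ref{small}.
\end{proof}

\begin{prop}\label{fern}
In the setting of Theorem \ref{A}, $\dim\TT=1+2d$.
\end{prop}

A \emph{refinement} of an eigenform $\pi$ unramified above $p$ is a choice of a crystalline Frobenius eigenvalue at each $v\mid p$. It determines characters $\eta_v$ of $F_v^\times$, each algebraic times unramified. We normalize them so that $D_{\rm rig}(\rho_\pi|_{G_v})(\eta_v^{-1})$ has smallest Hodge filtration jump $0$ at each embedding, and the chosen eigenvalue becomes $1$. The \emph{slope} at $v$ is the valuation of $\eta_v$ at a uniformizer.

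We use the cuspidal Hilbert eigenvariety \cite{AIP}, restricted to a fixed value of $2n-k$, and the classicality theorem of \cite{Bi}. They give the following for each refined $\pi$. There is a pointed reduced affinoid $\mathcal U$ of pure dimension $d$, carrying a pseudorepresentation and characters $\eta_v$. These specialize at the base point to those of $\pi$, and their values generate the completed local ring there. The base point has a basis of neighborhoods in which, for any $C$, the following points are Zariski dense: those of refined eigenforms that are unramified above $p$, have a fixed tame level, and have all weights at least $C$.

\begin{proof}
Suppose that $\pi$ is a point of $R$. After shrinking $\mathcal U$, the determinant, the residual representation, the slopes, and the traces of inertia away from $p$ are constant on it. Nearby eigenforms are not special at any $v\nmid p$, because the two local characters of $\pi_v$ do not differ by the norm character, and this is an open condition. So nearby eigenforms are points of $R$, and $\mathcal U$ maps to $\Spec R$. Since $\rho_\pi$ is irreducible, we may also assume that $\mathcal U$ carries a representation.

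Let $\mathcal Z$ be the set of modular points of $R$ that have no CM, are unramified above $p$, and have distinct Frobenius eigenvalues at each $v\mid p$. It is nonempty. Indeed, $\pi_0$ has a refinement whose slopes are all positive. Nearby eigenforms of large weight have the same slopes, so their eigenvalues are distinct. They have no CM, since a nonzero slope of a CM form is at least a fixed multiple of $\min_\tau(k_\tau-1)$.

Let $Z$ be the reduced closure of $\mathcal Z$ in $\Spec R[1/p]$, and choose $\pi\in\mathcal Z$ at which $Z$ is regular. Take two refinements of $\pi$ that differ at every $v\mid p$, with affinoids $\mathcal U,\mathcal U'$ and characters $\eta_v,\eta_v'$. The CM points lie in a closed set not containing $\pi$. So after shrinking, points of $\mathcal Z$ are dense in $\mathcal U$ and $\mathcal U'$, and both map to $Z$. We show that the direct sum of their tangent spaces injects into that of $Z$. This gives $\dim Z\ge2d$, which suffices by Lemma~\ref{upper}.

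Consider two tangent vectors $(\tilde\rho,\tilde\eta)$ and $(\tilde\rho,\tilde\eta')$ with the same image $\tilde\rho$ over $E[\epsilon]$. Fix $v\mid p$. By \cite[\S4.4]{KPX}, the cohomology of $D_{\rm rig}(\rho_{\mathcal U}|_{G_v})(\eta_v^{-1})$ is computed, compatibly with base change, by a complex of finite projective modules in degrees $0,1,2$. So its $H^0$ over any base $B$ is $\Hom(\mathcal M,B)$ for a coherent module $\mathcal M$ on $\mathcal U$. At a point of $\mathcal Z$ this $H^0$ is $D_{\rm cris}^{\varphi=1}$, which has dimension one whether or not the refinement is critical. As $\mathcal U$ is reduced, $\mathcal M$ is invertible near the base point. The same holds on $\mathcal U'$. We obtain a map of $(\varphi,\Gamma)$-modules
\begin{equation}\label{twolines}
\mathcal R(\tilde\eta_v)\oplus\mathcal R(\tilde\eta'_v)\longrightarrow D_{\rm rig}(\tilde\rho|_{G_v}).
\end{equation}
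It becomes an isomorphism after inverting Fontaine's element $\mathbf t$, since this is true modulo $\epsilon$.

At each embedding, the weights of $\tilde\eta_v$ and $\tilde\eta'_v$ are roots of the Sen polynomial of $\tilde\rho$, by density. They lift the same simple root, so they are equal. By \eqref{twolines} their sum differs from the weight of $\psi$ by an integer, so they are constant. Thus $\tilde\eta_v$ and $\tilde\eta'_v$ are algebraic times unramified, and $\tilde\rho|_{G_v}$ is crystalline by \eqref{twolines}. Away from $p$ the class of $\tilde\rho$ is unramified. By \eqref{NT}, $\tilde\rho$ is trivial. Its Frobenius eigenvalues are then constant, and so are $\tilde\eta$ and $\tilde\eta'$.
\end{proof}

\section{The partially full Hecke algebra at auxiliary level}\label{aux}

We remain in the setting of Theorem~\ref{A} through Section~\ref{proofA}. Let $e$ be a common multiple of the orders of all automorphisms of polarized abelian varieties of dimension $d$, and let $N>v_p(e)$. Let $Q=\{v_1,\dots,v_r\}$ be a set of places prime to $p\mathfrak d$ and to the level of $\pi_0$. Assume that they split completely in the field generated by all $p^{2N}$-th roots of all units of $F$. We assume nothing about $\rb(\Frob_{v_i})$.

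Put $\Delta=\prod_ik_{v_i}^\times/(k_{v_i}^\times)^{p^N}\cong(\ZZ/p^N)^r$. The ratio $g_{11}/g_{22}$ defines a surjection from $K=U_0(Q)\Af^\times$ to $\Delta$. Let $K'$ be its kernel.

\subsection{A modular form of trace one}
\begin{lemma}\label{traceone}
There is a form $u$ of parallel weight $(2n,n)$, fixed by $K'$, whose expansions \eqref{qexp} are integral, such that all expansions of $\sum_{\delta\in\Delta}\delta u$ are congruent to $1$.
\end{lemma}
\begin{proof}
Choose $M\ge3$ prime to $p$ and divisible by the $v_i$. Let $\mathcal X/\OO$ be the minimal compactification of the Hilbert modular variety for $\GL_2$ of full level $M$; see \cite{Chai,DP}, or \cite{Di} for an account allowing any $p$. It is projective and flat, and its boundary is a disjoint union of sections. The finite group $H=K/F^\times U(M)$ acts on it. Let $H'$ be the image of $K'$. We claim that the stabilizer of every geometric point lies in $H'$.

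Suppose that an element of $H$ fixes an interior point, given by a polarized abelian variety $A$ with real multiplication. It is then represented by the action $g\in K$, on the prime-to-$p$ Tate module, of an $\OO_F$-linear prime-to-$p$ quasi-isogeny $\beta$ of $A$ with $\beta^\dagger\beta=\nu\in F^\times$. The element $\beta^2/\nu$ is an automorphism of the polarized variety, so its order divides $e$. Modulo $v_i$ it is triangular, with diagonal entries $(g_{11}/g_{22})^{\pm1}$. Since $p^{2N}$ divides $Nv_i-1$, these entries are $p^N$-th powers.

The stabilizer of a cusp is the same in both fibers. If $g$ fixes a cusp, then, after adjusting $g$ by $U(M)$, the ratio of its eigenvalues is an element of $F^\times$. This ratio is a unit because $K$ is compact modulo its center. So $g_{11}/g_{22}$ is again a $p^N$-th power modulo each $v_i$. The claim follows, and $\mathcal X/H'\to\mathcal X/H$ is an \'etale $\Delta$-torsor.

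A power of the Hodge bundle descends to an ample line bundle $\mathcal L$ on $\mathcal X/H$. Sections of its powers on $\mathcal X/H'$ are $K'$-fixed forms of weight $(2n,n)$ with integral $q$-expansions. We may assume that $p-1$ divides $n$. Then, for $y_p$ a unit, \eqref{qexp} differs from the geometric $q$-expansion by a unit congruent to $1$; a general $y$ is a multiple of such a one by a totally positive element of $F$. After replacing $\mathcal L$ by a power, it has a section $h$ lifting a power of the Hasse invariant: lift on $\mathcal X$ by ampleness and take the norm under $H$. All expansions of $h$ are congruent to $1$.

The trace map of our torsor is a surjection of coherent sheaves. By Serre vanishing, $h^j$ is the trace of a section $u$ of $\mathcal L^j$ for $j$ large.
\end{proof}

\subsection{Flatness over the diamond operators}\label{types}
Let $v\nmid p$, and let $\chi_1,\chi_2$ be the restrictions to units of the characters of $\pi_{0,v}$. Let $v^a$ be the conductor of $\chi_2/\chi_1$, and let $\theta_v$ be the character $\chi_1(\det g)(\chi_2/\chi_1)(g_{22})$ of $U_0(v^a)$. If $a=0$ this means $\chi_1\circ\det$. By newform theory, a generic representation contains $\theta_v$ if and only if it is a principal series with these restrictions to units. It then contains $\theta_v$ once. The normalized Kirillov function of that vector takes values that are universal polynomials over $\OO$ in traces of elements of $G_v$. For $a>0$ this uses the idempotent of $\chi_1$ in the group ring of $\rb(I_v)$.

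For $\pi$ of determinant $\psi$, let $V_\pi$ be the space of prime-to-$p$ Kirillov functions that have type $\theta_v$ at each $v\notin Q$ and are fixed by $\ker(U_0(v)\to\Delta)$ at each $v\in Q$. Let $\gamma_i$ generate the pro-$p$ tame inertia at $v_i$, and let $\delta_i\in\Delta$ correspond to it. The group $\Delta$ acts on $V_\pi$ by translation. The operator $U_i$ acts by translation by a uniformizer at $v_i$, followed by restriction to integral $y_{v_i}$. These operators and the Kirillov values away from $pQ$ satisfy the conditions of \S\ref{duality}. They generate a commutative profinite ring $H$.

Let $M_Q$ be the direct factor of $H$ belonging to the $\pi$ with reduction $\rb$. It is an algebra over $R_{S_p\cup Q}[\Delta]$. Put
\[D_Q=\prod_i\big(Nv_i\cdot t(\Frob_{v_i})^2-(1+Nv_i)^2\psi(\Frob_{v_i})\big)\in R_{S_p\cup Q}.\]

\begin{prop}\label{MQ}\leavevmode
\begin{enumerate}
\item In $M_Q$ we have $\delta_i^2-t(\gamma_i)\delta_i+1=0$. The $2^r$ squarefree monomials $U^J$ span $M_Q$ over $R_{S_p\cup Q}[\Delta]$.
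\item $H_1(\Delta,M_Q)=0$.
\item Let $I_Q=\ker(R_{S_p\cup Q}\to\TT)$. Then $D_QI_Q$ kills $H_0(\Delta,M_Q)$. If $\sum a_JU^J$ vanishes in $H_0(\Delta,M_Q)$, with $a_J\in R_{S_p\cup Q}$, then all $a_J$ lie in $I_Q$.
\item Let $p=2$, and let $\chi$ be a quadratic character unramified outside $Q$. Then $M_Q$ has an automorphism with $t\mapsto\chi t$, $\delta_i\mapsto\pm\delta_i$ and $U_i\mapsto\pm U_i$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) If $V_\pi\neq0$, then $\pi_{v_i}$ is a subquotient of a tamely ramified principal series. By local-global compatibility, $\delta_i$ satisfies the characteristic polynomial of $\gamma_i$, and $U_i$ that of a Frobenius lift.

(2) Define an endomorphism $\phi$ of $\bar V$ as follows. Extend $c\in\bar V$ to the function on $\Af^\times$ that equals $c(y^p)$ if $y_p$ is a unit and is zero otherwise. Multiply the resulting $q$-expansions by those of $u$, and restrict to $y_p=1$. By Lemma~\ref{lift}, the extension is the reduction of a sum of functions $c_f$. Each $uf$ is a cusp form with the same central character and the same types away from $p$. So $\phi(c)\in\bar V$.

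By Lemma~\ref{traceone}, $\sum_\delta\delta\phi\delta^{-1}$ is the identity. Hence $H^1(\Delta,\bar V)=0$, and \eqref{dual} gives $H_1(\Delta,M_Q/\varpi)=0$. As $M_Q$ is $\OO$-flat, it follows that $H_1(\Delta,M_Q)=0$ and that $H_0(\Delta,M_Q)$ is $\OO$-flat.

(3) If $T\in M_Q$ kills the $\Delta$-fixed vectors, then $|\Delta|T=\sum_\delta(1-\delta)T$. So $H_0(\Delta,M_Q)$, being flat, acts faithfully on the $\Delta$-fixed vectors. These are the vectors of level $U_0(Q)$. If such a $\pi$ is special at some $v_i$, then it is killed by $D_Q$. The remaining $\pi$ are exactly the modular points of $R$. On each of them the $U^J$ are linearly independent, since $U_i$ is not scalar on the two-dimensional space of oldvectors at $v_i$.

(4) This automorphism is induced by $c(y)\mapsto\chi(y)c(y)$, which maps $V_\pi$ onto $V_{\pi\otimes\chi}$.
\end{proof}

\section{Patching at a large point}\label{patchsec}

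\begin{prop}\label{patch}
Let $\qq$ be a large point on a component $C$ of $\Spec\TT$ of dimension $1+2d$. Then every component of $\Spec R$ through $\qq$ lies in $\Spec\TT$.
\end{prop}

After enlarging $E$, the point $\qq$ is given by a representation $\rho:\Gamma\to\GL_2(\FF[[z]])$. Put $\kappa=\FF((z))$, and let $\ad=M_2(\kappa)$ with the adjoint action.

\subsection{Choice of auxiliary places}
Let $\Sigma$ be a finite set of places containing the real places, $S_p$, and the places where $\rb$ ramifies. Choose it so that the ring $\OO_\Sigma$ of $\Sigma$-integers is principal. Put $G=G_{F,\Sigma}$. Let $G'\subset G$ be the subgroup fixing all $p$-power roots of all elements of $\OO_\Sigma^\times$. The quotient $G/G'$ is solvable, so by Lemma~\ref{small} every open subgroup of $G'$ has Zariski dense image in $\PGL_2$. Thus $\rho|_{G'}$ is absolutely irreducible. Call $\sigma$ \emph{regular} if $\rho(\sigma)$ has distinct eigenvalues; such elements are dense in $G'$.

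Put $\varepsilon=1$ if $\mu_p\subset F$, and $\varepsilon=0$ otherwise. Then $h^0(G,\ad(1))=\varepsilon$.

\begin{lemma}\label{sigma}
There are regular $\sigma_1,\dots,\sigma_r\in G'$ such that the kernel of $H^1(G,\ad(1))\to\bigoplus_i\ad/(\sigma_i-1)$ has dimension at most $|\Sigma|-1+\varepsilon$.
\end{lemma}
\begin{proof}
The source is finite-dimensional, so it suffices to bound the common kernel of all regular $\sigma\in G'$. A cocycle $\phi$ in that kernel satisfies $\tr(\phi(\sigma)\rho(\sigma))=0$ for all regular $\sigma\in G'$, hence for all $\sigma\in G'$. So $(1+\epsilon\phi)\rho$ and $\rho$ have the same trace on $G'$. They are therefore conjugate \cite{Car}, and we may assume that $\phi|_{G'}=0$. The values of $\phi$ are then fixed by $G'$, so they are scalar. Finally, $H^1(G,\kappa(1))=\OO_\Sigma^\times\otimes\kappa$ has dimension $|\Sigma|-1+\varepsilon$.
\end{proof}

For each large $N$, Chebotarev's theorem gives a set $Q_N=\{v_{N,1},\dots,v_{N,r}\}$ disjoint from $\Sigma$, as in Section~\ref{aux}, with two further properties. Its places split in the field of $p^{2N}$-th roots of $\OO_\Sigma^\times$, and $\Frob_{v_{N,i}}\to\sigma_i$ in $G$ as $N\to\infty$. Put $\Gamma_N=\Gamma_{S_p\cup Q_N}$. Since $\OO_\Sigma$ is principal and its units are $p^N$-th powers at $Q_N$, class field theory gives a surjection $\Gamma_N\to(\ZZ/p^N)^r$ that kills $G_v$ for all $v\in\Sigma$.

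\subsection{Passing to the limit}
By the Frattini argument, $\Gamma_N$ is generated by $\gamma_1,\dots,\gamma_r$ and any lifts of a fixed set of generators of $\Gamma$. So there is a finitely generated free profinite group $\Psi$, with $r$ of its generators also called $\gamma_i$, and there are surjections $\Psi\to\Gamma_N$ lifting one fixed map $\Psi\to\Gamma$.

Let $P$ be the pseudodeformation ring of $\Psi$ with determinant $\psi$, and let $I=\ker(P\to\TT)$. Put $\PP=P[[y_1,\dots,y_r]]$, $\mathbf y=(y_1,\dots,y_r)$ and $s=2^r$. Let $1+y_i$ act as $\delta_i$. The monomials $U^J$ give a presentation $M_{Q_N}=\PP^s/J_N$. Lifting the Frobenius elements to $\Psi$ lifts $D_{Q_N}$ to some $D_N\in P$. Parts (2) and (3) of Proposition~\ref{MQ} say that
\begin{equation}\label{JN}
J_N\cap\mathbf y\PP^s=\mathbf yJ_N+\mathfrak b_N\PP^s,\qquad D_NI^{\oplus s}\subseteq(J_N\bmod\mathbf y)\subseteq I^{\oplus s},
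\end{equation}
where $\mathfrak b_N=\big((1+y_i)^{p^N}-1\big)_i$.

Pass to a subsequence along which all these data are eventually constant in each finite quotient. The kernels of $\Psi\to\Gamma_N$ converge to the kernel of a quotient $\Gamma_\infty$ of $\Psi$ that surjects onto $\Gamma$. We get maps $G_v\to\Gamma_\infty$ for $v\in\Sigma$, and a surjection $\Gamma_\infty\to\ZZ_p^r$ that kills their images. Every finite quotient of $\Gamma_\infty$ is a quotient of $\Gamma_N$ for large $N$, compatibly with the maps from the $G_v$.

We also get limits $J_N\to J_\infty$ and $D_N\to D$. The image of $D$ in $R$ is $\prod_i(t(\sigma_i)^2-4\psi(\sigma_i))$, so $D\notin\qq$. Let $R_\infty$ be the ring of totally odd pseudodeformations on $\Gamma_\infty$ with determinant $\psi$. Then $\Spec R\subseteq\Spec R_\infty\subseteq\Spec P$.

\subsection{The deformation side}
\begin{lemma}\label{algebra}
Let $B\to B_1$ be a map of complete local noetherian $\OO$-algebras with residue field $\FF$, where $B$ is normal. Let $x:B_1\to\FF[[z]]$ be a local map such that $\hat\Omega_{B_1/B}\otimes_x\kappa$ has dimension at most $b$. Then every prime $\pp\subseteq\ker x$ satisfies $\dim B_1/\pp\le\dim B+b$. If equality holds, $\pp$ is the only minimal prime contained in $\ker x$.
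\end{lemma}
\begin{proof}
Let $\hat B$ and $\hat B_1$ be the completed localizations of $B[[z]]$ and $B_1[[z]]$ at the kernels of their surjections onto $\FF[[z]]$. Both have residue field $\kappa$, and the relative cotangent space is $\hat\Omega_{B_1/B}\otimes_x\kappa$. So $\hat B_1$ is a quotient of a power series ring in $b$ variables over $\hat B$. By excellence that ring is a domain of dimension $\dim B+b$. Its quotient $\hat B_1/\pp\hat B_1$ has dimension $\dim B_1/\pp$, which gives the inequality. Equality forces $\pp\hat B_1=0$. Then $\pp$ vanishes in $(B_1)_{\ker x}$ by faithful flatness.
\end{proof}

\begin{lemma}\label{galois}
Let $Z$ and $Z_1$ be irreducible closed subsets of $\Spec R_\infty$ containing $\qq$, with $\dim Z\ge1+2d+r$. Then $Z_1$ lies in the twist of $Z$ by a character $\ZZ_p^r\to\{\pm1\}$.
\end{lemma}
\begin{proof}
For $v\in\Sigma$, consider the ring of lifts of $(\rho\bmod z)|_{G_v}$ with determinant $\psi$, subject to the following conditions. For $v\mid p$ there is no condition, and the relative dimension is $3+3[F_v:\QQ_p]$. For $v$ real, complex conjugation has trace zero, and the relative dimension is $2$. For other $v$, the lift is trivial on $I_v\cap\ker\rb$, and the ring is formally smooth of relative dimension $3$. Each ring is a flat complete intersection with normal special fiber; for $v\mid p$ this is \cite[Theorem 1.5]{BIP}. Since $\FF$ is perfect, the same holds for their completed tensor product $R^\loc$. So $R^\loc$ is normal, and
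\[\dim R^\loc=1+3|\Sigma|+2d.\]

Let $\tilde R$ classify a lift $\rho'$ of $\rho\bmod z$ to $\Gamma_\infty$ satisfying these local conditions, together with matrices $\beta_v\equiv1$ for $v\in\Sigma$. Here $\det\rho'$ is prescribed only on the groups $G_v$. The restrictions of $\beta_v^{-1}\rho'\beta_v$ give a map $R^\loc\to\tilde R$. Let $x:\tilde R\to\FF[[z]]$ be the point $(\rho,\beta_v=1)$.

Put $\ad_m=M_2(\FF[z]/z^m)$. An $R^\loc$-derivation $\tilde R\to\FF[z]/z^m$ at $x$ is determined by a cocycle $\Gamma_\infty\to\ad_m$ together with a trivialization on each $G_v$, $v\in\Sigma$. There are finitely many of these. So for $N$ large they inject into the set of such data for $G_{F,\Sigma\cup Q_N}$. By the Greenberg--Wiles formula, that set has cardinality
\[\frac{|{\rm Sel}^*|\cdot|\ad_m|}{|H^0(G,\ad_m(1))|}\prod_{v\in Q_N}|H^0(G_v,\ad_m(1))|,\]
where ${\rm Sel}^*\subseteq H^1(G,\ad_m(1))$ consists of the classes that vanish at $Q_N$. For $N$ large in terms of $m$, we may replace $\Frob_{v_{N,i}}$ by $\sigma_i$ in each factor. The cohomology groups of $G$ with coefficients in $M_2(\FF[[z]])(1)$ are finitely generated over $\FF[[z]]$. So by Lemma~\ref{sigma} the length of ${\rm Sel}^*$ is at most $m(|\Sigma|-1+\varepsilon)+O(1)$. The other factors have lengths $4m$, $\varepsilon m+O(1)$ and $2m+O(1)$, with errors independent of $m$. Letting $m\to\infty$, we see that Lemma~\ref{algebra} applies with $b=|\Sigma|+3+2r$. Its bound is
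\begin{equation}\label{bound}
\dim R^\loc+b=4|\Sigma|+4+2d+2r.
\end{equation}

In the scheme of representations over $R_\infty$, take the closure of the preimage of the irreducible locus of $Z$. It is integral, with generic fiber of dimension $3$ over $Z$, and it contains $\rho$. Complete it at $\rho\bmod z$ and choose a component $Z^\square$ through $\rho$. Then $Z^\square$ dominates $Z$, and $\dim Z^\square=\dim Z+3$ by the dimension formula and excellence.

Twisting by the universal character of $\ZZ_p^r$ and adjoining the $\beta_v$ gives a map
\[\tilde R\longrightarrow\OO(Z^\square)[[\ZZ_p^r]][[\beta_v-1:v\in\Sigma]].\]
It is finite, because the determinant recovers the square of the twisting character. Its image in $\Spec\tilde R$ is irreducible, contains $x$, and has dimension $\dim Z+3+r+4|\Sigma|$. This is at least \eqref{bound}. So the image is the only component of $\Spec\tilde R$ through $x$.

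It therefore contains the set $Z_1^\square$ constructed in the same way from $Z_1$. The representation at the generic point of $Z_1^\square$ is thus $\rho'\otimes\chi$, with $\rho'$ a point of $Z^\square$ and $\chi$ a character of $\ZZ_p^r$. Comparing determinants gives $\chi^2=1$.
\end{proof}

\subsection{The Hecke side}
\begin{proof}[Proof of Proposition \ref{patch}]
Put $M_\infty=\PP^s/J_\infty$. The relations defining $R_\infty$ are limits of relations defining the rings $R_{S_p\cup Q_N}$, so $P$ acts on $M_\infty$ through $R_\infty$. The elements $(1+y_i)^2-t(\gamma_i)(1+y_i)+1$ kill $M_\infty$. Hence its support is finite over a closed set $Z_\infty\subseteq\Spec R_\infty$.

By Proposition~\ref{MQ}(4), each quadratic character of $\ZZ_p^r$ gives a semilinear automorphism of $\PP^s$ preserving $J_N$. There are finitely many choices of signs, so one such automorphism preserves $J_\infty$. Thus $Z_\infty$ is stable under these twists.

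We claim that $D(J_\infty\cap\mathbf y\PP^s)\subseteq\mathbf yJ_\infty$. Let $h=\lim h_N$ lie in $\mathbf y\PP^s$, with $h_N\in J_N$. Fix generators $e_j$ of $I^{\oplus s}$. The reductions of the $h_N$ modulo $\mathbf y$ lie in $I^{\oplus s}$ and tend to $0$. By Artin--Rees they can be written as $\sum_ja_{Nj}e_j$ with $a_{Nj}\to0$. By \eqref{JN} there are $f_{Nj}\in J_N$ congruent to $D_Ne_j$ modulo $\mathbf y$, and then
\[D_Nh_N-\sum_ja_{Nj}f_{Nj}\in J_N\cap\mathbf y\PP^s=\mathbf yJ_N+\mathfrak b_N\PP^s.\]
The left side tends to $Dh$, and $\mathfrak b_N\to0$. The claim follows by compactness.

The claim says that $D$ kills the first Koszul homology of $\mathbf y$ on $M_\infty$. So $\mathbf y$ is a regular sequence on the localization of $M_\infty$ at the generic point of $C$. This localization is nonzero, because $M_\infty$ surjects onto $\TT^s$ by \eqref{JN}. Hence $C$ lies in an irreducible closed set $Z\subseteq Z_\infty$ of dimension at least $1+2d+r$.

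Let $\pp\subseteq\qq$ be a minimal prime of $R$. By Lemma~\ref{galois} and stability under twists, $\pp\in Z_\infty$. Choose a prime in the support of $M_\infty$ above $\pp$. It contains each $y_i^2$, since $t(\gamma_i)=2$ in $R$. So it lies in the support of $M_\infty/\mathbf y$, which is killed by $DI$ by \eqref{JN}. As $D\notin\pp$, we conclude that $I\subseteq\pp$.
\end{proof}

\section{An $R=\TT$ theorem in minimal level}\label{proofA}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition~\ref{fern}, $\Spec\TT$ has a component of dimension $1+2d$. It contains a large point by Lemma~\ref{small}. By Proposition~\ref{patch}, some component of $\Spec R/\varpi$ lies in $\Spec\TT$.

Let $C_1$ be any component of $\Spec R/\varpi$ that lies in $\Spec\TT$. It has dimension at least $2d$ and $\TT$ is flat, so $C_1$ lies in a component of $\Spec\TT$ of dimension $1+2d$. Suppose that another component $C_2$ meets $C_1$ in dimension at least $2d-1$. Since $2d-1>d$, the intersection contains a large point. So $C_2\subseteq\Spec\TT$ by Proposition~\ref{patch}. By Proposition~\ref{conn}, every component of $\Spec R/\varpi$ therefore lies in a component of $\Spec\TT$ of dimension $1+2d$.

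In particular, all components of $\Spec R$ have characteristic zero. Each has dimension at least $1+2d$ by Proposition~\ref{conn}, so it contains a large point. By Proposition~\ref{patch} it lies in $\Spec\TT$. Hence $R^\red=\TT$, of pure dimension $1+2d$.

Suppose that $\rb$ is absolutely irreducible. The lifting ring of $\rb$ is a power series ring in three variables over $R$, so it has dimension $4+2d$. By Lemma~\ref{pres} it is the quotient of the completed local ring of $X$, a complete intersection of dimension $1+2d+3g$, by $3(g-1)$ equations. So $R$ is a complete intersection. Each component of $\Spec R$ contains a modular point without CM, and this point is regular by Lemma~\ref{upper}. Thus $R$ is Cohen--Macaulay and generically reduced, hence reduced.
\end{proof}

\section{Mod-$p$ Hecke algebras of nonminimal level}\label{modp}

\subsection{Restriction to the diagonal}
\begin{proof}[Proof of Theorem \ref{B}]
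If $F'=\QQ$, replace it by the first layer of the cyclotomic $\ZZ_p$-extension. Put $\ell=[F':F]$, a power of $p$, and $B=\bar R_S^\red$. Let $t$ be the universal trace over $B$, and $t'$ its restriction to $G_{F'}$.

We first show that $t'$ is minimally ramified. Let $\rho$ be the semisimple representation at a minimal prime of $B$, and let $v\in S\setminus S_p$. The image of $I_v\cap\ker\rb$ in $\Gamma_S$ is procyclic, with a generator conjugate to its $Nv$-th power. Its eigenvalues under $\rho$ are thus roots of unity. Since we are in characteristic $p$, the group $\rho(I_v)$ is finite. Its Sylow $p$-subgroup is cyclic and unipotent, so it has order at most $p$. As $F'/F$ is ramified at $v$, the image of inertia at a place of $F'$ above $v$ has order prime to $p$.

So $t'$ defines a map to $B$ from the ring $R$ of Theorem~\ref{A} for $F'$. Since $B$ is reduced, this map factors through $\TT$. Let $\phi:B\to\FF$ be a continuous linear form. By \eqref{dual} and Lemma~\ref{lift}, there are cusp forms $f_j$ over $F'$, spherical outside $S$ and with one central character independent of $\phi$, such that $c'=\sum c_{f_j}$ is integral and
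\[c'(y)\equiv\begin{cases}\phi\big(t'((y\mathfrak d_{F'})^S)\big)&\text{if $y_S$ is a unit,}\\0&\text{otherwise.}\end{cases}\]
The superscript denotes the part prime to $S$, and $t'$ vanishes on nonintegral ideals. The right side is invariant under $\Gal(F'/F)$.

Restrict the $f_j$ to $\GL_2(\Af)\times\mathfrak H^d$. We obtain cusp forms over $F$, spherical outside $S$. Their expansions \eqref{qexp} add up to
\[c(y)=\sum_{\xi\gg0,\ {\rm Tr}_{F'/F}\xi=1}c'(\xi y).\]
The $p$-group $\Gal(F'/F)$ permutes the $\xi$, and its only fixed point is $1/\ell$. Hence $c(\ell y)\equiv c'(y)$. The relative different is supported in $S$. Also $t'(\fa\OO_{F'})=t(\fa)^\ell$ for $\fa$ prime to $S$, because in characteristic $p$ we have $\tr{\rm Sym}^j(g^p)=(\tr{\rm Sym}^jg)^p$.

Taking $y_S=1$, we conclude that $\fa\mapsto\phi(t(\fa)^\ell)$ is the reduction of an integral linear combination of functions $\lambda_\pi$. Here the $\pi$ are eigenforms over $F$, unramified outside $S$. They have a common central character, hence a common determinant $\psi_1$. The formula for central characters in \S\ref{forms} gives $\psi_1\equiv(\det\rb)^\ell$, since $Nv^{\ell-1}\equiv1$.

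This holds for every $\phi$. By \eqref{dual}, the rule $T_v\mapsto t(\Frob_v)^\ell$ extends to a continuous homomorphism to $B$ from the completed Hecke algebra of determinant $\psi_1$. Its image is the subring $B^\ell$, which is isomorphic to $B$ by Frobenius. Undoing the Frobenius gives a continuous map $\mathbb H_S\to B$ with $T_v\mapsto t(\Frob_v)$ and $S_v\mapsto\det\rb(\Frob_v)$. So $\bar R_S\to B$ factors through $A_S$, and $\bar R_S^\red=A_S^\red$.

Finally, $B^\ell$ is a quotient of the special fiber of a ring $\TT_S$, formed with $\psi_1$ and a Frobenius twist of $\rb$. So $\dim B\le2d$ by Lemma~\ref{upper}. Proposition~\ref{conn} gives the opposite bound on each component.
\end{proof}

\subsection{The case $p=2$}
\begin{proof}[Proof of Theorem \ref{C}]
The representation $1\oplus1$ comes from odd level. Indeed, choose a CM quadratic extension of $F$ unramified above $2$, and a Hecke character of it whose infinity type is a CM type. A suitable power of this character is everywhere unramified and has trivial reduction. Its automorphic induction is an eigenform of odd level with reduction $1\oplus1$.

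So let $\rb$ be the reduction of an eigenform $\pi$ of odd level. It suffices to find a totally real Galois $2$-extension $F'/F$, ramified at the odd places of $S$, over which $\rb$ has a minimal lift. Then Theorem~\ref{B} applies to the set $S'$ of places that divide $2$ or ramify in $F'$, provided that $S'$ contains $S$, as it does. Since $\bar R_S$ is a quotient of $\bar R_{S'}$, Proposition~\ref{conn} gives its dimension.

We follow the base change argument of \cite{SW01}. By weak approximation we may pass through totally real quadratic extensions with prescribed completions at finitely many places. At an odd place, every two-dimensional Weil representation is reducible or induced, and characters of units of $2$-power order are tame. So we may arrange that the degree is even and that each $\pi_v$ is a subquotient of a principal series whose characters have odd order on units. We may also make $Nv-1$ divisible by any given power of $2$ at the places where $\pi$ is special. Choose each quadratic step ramified at a new odd place. Then the $2$-power roots of unity of degree at most two over the field remain of bounded order.

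Transfer $\pi$ to the totally definite quaternion algebra that is split at all finite places. Use the types $\theta_v$ of \S\ref{types}, except at a special place, where we use a character $\chi\circ\det$ of the Iwahori subgroup. The space of integral forms is $\bigoplus_i\Lambda^{G_i}$, where $\Lambda$ is a lattice in the weight and type and the $G_i$ are the finite isotropy groups modulo the center.

At each special place, multiply the type by $\mu_v(g_{11}/g_{22})$, where $\mu_v$ is a character of $k_v^\times$ of order $4$. The eigenvalue ratios in the $G_i$ are roots of unity of degree at most two. So by our choice of $Nv$, this character is trivial on every $G_i$. The old and new spaces therefore have the same reduction modulo $\varpi$ as Hecke modules. Hence $\rb$ comes from a form whose component at each formerly special place is a principal series, with characters $\chi\mu_v^{\pm1}$ on units.

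Further quadratic extensions kill the $\mu_v$ and introduce ramification at the odd places of $S$. The Galois closure over $F$ of the resulting tower is a totally real $2$-extension, and it has the required properties.
\end{proof}

\section{Complements and questions}

For $F=\QQ$, $p=2$ and $\rb=1\oplus1$, the ring $\bar R_{\{2,N\}}$ is the ring $\hat{\mathcal R}(N,\FF_2)_{1\oplus1}$ of \cite{DM}. For $N=3,5$ the results of that paper are finer than ours: they work at the exact level $\Gamma_0(N)$ and they give equations. The following points are not settled here.
\begin{enumerate}
\item Is the ring $R$ of Theorem~\ref{A} reduced when $\rb$ is reducible?
\item Does Theorem~\ref{A} hold in nonminimal level? Proposition~\ref{conn} already applies there. The obstacle is that the local lifting rings away from $p$ have several components, so Lemma~\ref{algebra} does not apply to them.
\item For odd $p$, the hypothesis of Theorem~\ref{B} forces $Nv\equiv1\bmod p$ for $v\in S\setminus S_p$. Can this restriction be removed over a general $F$? Can one always take $S'=S$ in Theorem~\ref{C}?
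\end{enumerate}

\end{document}
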